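\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}\newtheorem{df}[thm]{Definition}
\newtheorem{qs}[thm]{Question}
\newcommand{\bb}{\mathbb}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{\normalsize\textbf{Strong exceptional collections of maximal length need not be full:\\ toric Fano varieties and the rank question for tilting modules}}
\author{Claude}
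\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A distinguished basis of thimbles in the mirror to a toric Fano variety is a full exceptional collection with one object for each critical point. We show that having this many objects does not force an exceptional collection to be full, even when it consists of vector bundles with no higher extensions between them. Our example lives on a product of toric del Pezzo surfaces and projective lines. The same method gives a negative answer to the rank question of tilting theory: there is an algebra of finite global dimension with $19$ simple modules and a self-orthogonal module with $19$ distinct indecomposable summands that is not tilting. The corresponding statement for tilting complexes over symmetric algebras fails as well.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth toric Fano variety, and let $W$ be its Hori-Vafa superpotential with generic coefficients. The number of critical points of $W$ is the rank of $K_0(X)$. Homological mirror symmetry identifies $D^b(X)=D^b\Coh(X)$ with a Fukaya category of $W$ (see \cite{Ab,Kuw,GS,GPS}), in which a distinguished basis of Lefschetz thimbles is a full exceptional collection. The most useful exceptional collections are the \emph{strong} ones, whose morphisms all have degree zero. A full strong collection presents $D^b(X)$ as the derived category of a finite dimensional algebra \cite{Bo}.

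In \cite{Han}, Hanlon showed that rotating the coefficients of $W$ is mirror to tensoring by line bundles. He conjectured that each line bundle is mirror to a thimble, and discussed when this would produce a full strong exceptional collection. There are two requirements: the thimbles must account for all critical points, and their vanishing paths must be disjoint. On the algebraic side, the first requirement is a count of objects, and the visible consequence of the second is a vanishing of morphisms. Both can be checked in examples, while generation is much harder. We are led to the following question.

\begin{qs}\label{q}
Is a strong exceptional collection of length $\operatorname{rk}K_0(X)$ necessarily full?
\end{qs}

The answer is yes for del Pezzo surfaces \cite{Pi}, and for collections of line bundles on several classes of varieties and stacks of Picard rank at most two \cite{BW,AW,Ya}. Kuznetsov conjectured a positive answer, without the word strong, in any category having a full exceptional collection \cite[Conjecture 1.10]{Kuz}. Krah disproved this on the blow-up of $\bb{P}^2$ in ten points \cite{Kr}. However, his collection is as far from strong as possible. It has no morphisms of degree zero between distinct members, and this is exactly how he shows that it is not full. We prove that strongness does not help. Write $\bb{F}_1$ for the blow-up of $\bb{P}^2$ at a point.

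\begin{thm}\label{main}
There are integers $a,b$ such that the toric Fano variety $X=\bb{F}_1^{\,a}\times(\bb{P}^1)^b$ has a strong exceptional collection of vector bundles of length $4^a2^b=\operatorname{rk}K_0(X)$ that is not full.
\end{thm}

Question \ref{q} has an older counterpart in representation theory. Let $B$ be a finite dimensional algebra, and let $T$ be a module of finite projective dimension with $\Ext^i(T,T)=0$ for all $i>0$. Then $T$ is \emph{tilting} if it generates the category of perfect complexes as a thick subcategory. The \emph{rank question} asks whether $T$ is tilting as soon as its number of nonisomorphic indecomposable summands equals the number of simple $B$-modules. Bongartz proved this in projective dimension at most one \cite{Bon}. The general question goes back at least to Rickard and Schofield \cite{RS}; see also \cite{Hap}.

\begin{thm}\label{rank}
There is a finite dimensional algebra $B$ with $19$ simple modules and with no oriented cycles in its quiver, together with a module $T$ having $19$ nonisomorphic indecomposable summands, such that $\Ext^i_B(T,T)=0$ for all $i>0$ and $T$ is not tilting. The summands of $T$ form a strong exceptional collection.
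\end{thm}

\begin{thm}\label{symm}
There is a finite dimensional symmetric algebra $\Lambda$ and a perfect complex $U$ with $\Hom(U,U[i])=0$ for all $i\neq0$ such that the indecomposable summands of $U$ give a basis of the Grothendieck group of perfect complexes, but $U$ is not a tilting complex.
\end{thm}

All three examples are defined over $\bb{Q}$, and so exist over every field of characteristic zero. The bundles in Theorem \ref{main} are not all line bundles, and we do not settle Question \ref{q} for line bundles. We first illustrate the operation behind the three theorems.

\subsection{Example: Trading an extension for a homomorphism}

Let $B$ be the path algebra of the $A_2$ quiver over a field $k$, with simple modules $S,S'$ such that $\Ext^1(S,S')=k$. The pair $(S,S')$ is exceptional but not strong. Add a vertex to $B$ whose projective module $\Pi$ has radical $B^*$, the sum of the two indecomposable injectives. Then $\Pi$ is also injective and has socle $S\oplus S'$. The triple $(S,\Pi,\Pi/S')$ is exceptional, and there is an exact sequence
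\[ 0\to\Hom(S,\Pi)\to\Hom(S,\Pi/S')\to\Ext^1(S,S')\to0. \]
The extension class has become a homomorphism, and the triple is strong. The length of the collection and the rank of the Grothendieck group have both increased by one.

\subsection{Outline of proof}

In general, we insert a new exceptional object at a chosen position in a collection and mutate the members on one side through it. If the new object is sufficiently close to being projective, every extension crossing that position drops by one degree and no new higher extensions appear. The part of the category that the collection fails to generate is unchanged. For modules, the new object comes from a one-point extension as in the example. For sheaves on $X$, it is a very negative line bundle on $X\times\bb{P}^1$. Six such steps make Krah's collection strong, which proves Theorem \ref{rank}.

For Theorem \ref{main}, we must first move Krah's collection to a toric variety. An embedding of derived categories is not enough, as the operation above needs sheaves and not complexes. We therefore construct an embedding that is exact on abelian categories and whose complement is generated by exceptional sheaves. It passes through representations of finite posets, and the main step uses simplicial complexes with compatible higher dimensional spanning trees.

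\subsection{Relationship to other results}

The failure of generation in all of our examples comes from Krah's phantom category. Kalck observed that it gives a phantom in the derived category of a finite dimensional algebra, and a presilting complex with the maximal number of summands that is not silting \cite{Ka,Kr}. That complex has self-extensions of negative degree, so it is neither a module nor a partial tilting complex. A Fano fourfold containing Krah's phantom is recorded in \cite[Problem 21]{JS}. In a related direction, Nordskova \cite{No} has found full exceptional collections on a weak Fano threefold that are not connected by mutations.

There are two standard ways to remove higher extensions from an exceptional collection. Shifting the objects creates extensions of negative degree \cite{AI}. The universal extensions used by Hille and Perling \cite{HP} remove only $\Ext^1$, and they destroy exceptionality. Our operation is the classical dimension shift by syzygies, arranged to be a mutation in a slightly larger category.

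Section \ref{expand} is in the spirit of Orlov's realization of exceptional collections on towers of projective bundles \cite{Or}, and of the presentation of algebras as localizations by Neeman, Ranicki and Schofield \cite{NRS}. The idea of realizing a representation of a poset as the homology of a filtered complex is due to Carlsson and Zomorodian \cite{CZ}. The passage to symmetric algebras follows Rickard \cite{Ri}.

\subsection{Organization}

Section \ref{strong} recalls Krah's example (\ref{defects}), introduces the basic operation (\ref{cuts}), proves Theorems \ref{rank} and \ref{symm} (\ref{modules}), and gives the geometric version (\ref{products}). Section \ref{expand} constructs the exact embeddings into sheaves on $\bb{F}_1^{\,n}$. Section \ref{final} contains the proof of Theorem \ref{main} and its mirror interpretation.

\section{Removing higher extensions}\label{strong}

The goal of this section is to make an exceptional collection strong without changing what it fails to generate. We work over $k=\bb{Q}$. Modules are finite dimensional right modules, and functors are $k$-linear. Since $\RHom$ commutes with extension of scalars, exceptionality and strongness persist over any larger field, and so does the existence of a nonzero object orthogonal to a collection.

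\subsection{The defect of a collection}\label{defects}

A sequence $\cE=(E_1,\dots,E_m)$ in a triangulated category $\mathcal{D}$ is exceptional if $\RHom(E_i,E_i)=k$ for all $i$ and $\RHom(E_j,E_i)=0$ for $j>i$. In every category below, $\RHom$ has finite total dimension and $K_0$ is free of finite rank. We use the basic properties of mutations from \cite{Bo}.

\begin{df}
The \emph{defect} of $\cE$ is the Verdier quotient $\mathcal{D}/\langle\cE\rangle$, or equivalently the orthogonal $\cE^\perp$.
\end{df}

The collection is full exactly when its defect is zero. Since $K_0(\mathcal{D})=\bb{Z}^m\oplus K_0(\cE^\perp)$, it has length $\operatorname{rk}K_0(\mathcal{D})$ exactly when its defect has vanishing $K_0$. In that case its classes form a basis of $K_0(\mathcal{D})$.

Let $S$ be the blow-up of $\bb{P}^2$ at distinct $k$-points, with line class $h$ and exceptional curves $e_1,\dots,e_n$. It is standard that
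\begin{equation}\label{standard}
\big(\cO,\cO(e_1),\dots,\cO(e_n),\cO(h),\cO(2h)\big)
\end{equation}
is a full strong exceptional collection.

\begin{thm}[{Krah \cite[Theorem 1.1]{Kr}}]\label{krah}
Let $S$ be the blow-up of ten points in general position. Set $D_i=-6h+2\sum_je_j-e_i$ and $F=-19h+6\sum_je_j$. Then
\begin{equation}\label{krahcol}
\big(\cO,\cO(D_1),\dots,\cO(D_{10}),\cO(F),\cO(2F)\big)
\end{equation}
is an exceptional collection that is not full.
\end{thm}

Krah works over $\bb{C}$. General position in his proof means that the points are distinct and that finitely many explicit divisors have no sections. This is a nonempty Zariski open condition, so we may take the points to be rational. We fix such a surface $S$ and write $\mathcal{P}$ for the defect of \eqref{krahcol}. Thus $\mathcal{P}\neq0$ and $K_0(\mathcal{P})=0$.

\subsection{Cutting a collection}\label{cuts}

For objects $E,E'$ of an abelian category, let $\epsilon(E,E')$ be the largest $i$ with $\Ext^i(E,E')\neq0$, or zero if there is none. An exceptional collection in an abelian category is strong exactly when $\epsilon$ vanishes on all pairs of its members.

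\begin{lem}\label{cut}
Let $(\Pi,E_1,\dots,E_m)$ be an exceptional collection of objects of an abelian category. Suppose that for each $i$ we have $\epsilon(\Pi,E_i)=0$ and an exact sequence
\begin{equation}\label{syz}
0\to\Omega E_i\to\Hom(\Pi,E_i)\otimes\Pi\xrightarrow{\ \mathrm{ev}\ }E_i\to0.
\end{equation}
Then, for $0\le j\le m$, the sequence
\[ (\Omega E_1,\dots,\Omega E_j,\Pi,E_{j+1},\dots,E_m) \]
is exceptional and generates the same subcategory. Moreover, for all $i,l$,
\begin{gather*}
\epsilon(\Omega E_i,\Pi)=0,\qquad \epsilon(\Omega E_i,\Omega E_l)=\epsilon(E_i,E_l),\\
\epsilon(\Omega E_i,E_l)=\max\{\epsilon(E_i,E_l)-1,0\}.
\end{gather*}
\end{lem}
\begin{proof}
Up to a common shift, the $\Omega E_i$ are the left mutations of the $E_i$ through $\Pi$. This gives the first assertion and $\RHom(\Omega E_i,\Omega E_l)\cong\RHom(E_i,E_l)$. Applying $\RHom(-,\Pi)$ to \eqref{syz} gives $\RHom(\Omega E_i,\Pi)\cong\Hom(\Pi,E_i)^*$. Applying $\RHom(-,E_l)$ and using $\epsilon(\Pi,E_l)=0$ gives $\Ext^d(\Omega E_i,E_l)\cong\Ext^{d+1}(E_i,E_l)$ for all $d\ge1$.
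\end{proof}

We call this operation \emph{cutting at position $j$}. It lowers by one every positive value $\epsilon(E_i,E_l)$ with $i\le j<l$ and preserves the other values.

\begin{rem}\label{six}
The collection \eqref{krahcol} has four blocks, namely $\cO$, the $\cO(D_i)$, $\cO(F)$, and $\cO(2F)$. The bundles in the second block are mutually orthogonal because $\cO(e_i-e_l)$ is acyclic for $i\ne l$. Since $S$ is a surface, $\epsilon\le2$ on all pairs. Therefore, two cuts at each of the three gaps between blocks make the collection strong, provided that we can supply an object $\Pi$ each time.
\end{rem}

\subsection{The rank question}\label{modules}

We call a basic finite dimensional algebra \emph{directed} if its indecomposable projectives can be ordered to form an exceptional collection. Such an algebra has no oriented cycles in its quiver and has finite global dimension.

For an algebra $A$ and an $A$-module $M$, the \emph{one-point extension} $A[M]$ is the triangular matrix algebra whose modules are the triples $(N,V,\phi)$, where $N$ is an $A$-module, $V$ is a vector space, and $\phi\colon V\otimes M\to N$ is $A$-linear. We identify $N$ with $(N,0,0)$. The indecomposable projectives of $A[M]$ are those of $A$ together with $\Pi=(M,k,\id)$. Hence
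\begin{equation}\label{ope}
\RHom\big(N',(N,V,\phi)\big)=\RHom_A(N',N),\qquad\RHom\big(\Pi,(N,V,\phi)\big)=V,
\end{equation}
and $D^b(A[M])=\langle D^b(A),\Pi\rangle$. The directed algebras are precisely those obtained from $k$ by repeated one-point extensions.

\begin{prop}\label{algstep}
Let $A$ be directed, let $\cE=(E_1,\dots,E_m)$ be an exceptional collection of $A$-modules, and let $0\le j\le m$. There is an exceptional collection
\[ (E'_1,\dots,E'_j,\Pi,E'_{j+1},\dots,E'_m) \]
of $A[A^*]$-modules with the same defect as $\cE$. The function $\epsilon$ vanishes on the pairs containing $\Pi$. For $i<l$, the value $\epsilon(E_i',E_l')$ is $\max\{\epsilon(E_i,E_l)-1,0\}$ if $i\le j<l$, and is $\epsilon(E_i,E_l)$ otherwise.
\end{prop}
\begin{proof}
Let $N$ be an $A$-module. Since $A^*$ is an injective cogenerator, \eqref{ope} gives $\RHom(N,\Pi)=N^*$, and the coevaluation map $N\to N\otimes_k\Pi$ is injective. Define $\Theta N$ by
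\begin{equation}\label{theta}
0\to N\to N\otimes_k\Pi\to\Theta N\to0.
\end{equation}
This is the right mutation of $N$ through $\Pi$. Thus $(\Pi,\Theta E_1,\dots,\Theta E_m)$ is exceptional, and $\RHom(\Theta E_i,\Theta E_l)=\RHom_A(E_i,E_l)$. This collection generates $\langle\cE,\Pi\rangle$, so it has the same defect as $\cE$.

Applying $\RHom(\Pi,-)$ to \eqref{theta} shows that $\RHom(\Pi,\Theta N)=N$, in degree zero, and that the surjection in \eqref{theta} is the evaluation map. Now cut at position $j$ using Lemma \ref{cut}.
\end{proof}

Let $G$ be the sum of the bundles \eqref{standard} on $S$, and let $B_0=\End(G)$. This is a directed algebra with $13$ simple modules, and $\RHom(G,-)\colon D^b(S)\to D^b(B_0)$ is an equivalence \cite{Bo}. By Serre vanishing, it takes a sufficiently ample twist of \eqref{krahcol} to a collection $\cE_0$ of modules. The defect of $\cE_0$ is $\mathcal{P}$.

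\begin{proof}[Proof of Theorem \ref{rank}]
Apply Proposition \ref{algstep} to $\cE_0$ six times, at the positions given in Remark \ref{six}. We obtain a directed algebra $B$ with $19$ simple modules and a strong exceptional collection of modules $(T_1,\dots,T_{19})$ with defect $\mathcal{P}$. The $T_i$ are indecomposable and pairwise nonisomorphic. Their sum $T$ has no higher self-extensions, and it does not generate because $\mathcal{P}\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symm}]
The trivial extension $\Lambda=B\ltimes B^*$ is a symmetric algebra. Set $U_i=T_i\otimes^L_B\Lambda$ and $U=\bigoplus U_i$. These complexes are perfect. Adjunction and Serre duality for $B$ give
\[ \RHom_\Lambda(U_i,U_l)=\RHom_B(T_i,T_l)\oplus\RHom_B(T_l,T_i)^*, \]
which is concentrated in degree zero.

The functor $-\otimes^L_\Lambda B$ takes $U_i$ to $T_i$ and $\Lambda$ to $B$. As the kernel of $\Lambda\to B$ is nilpotent, this functor kills no nonzero perfect complex, and it induces an isomorphism on Grothendieck groups of perfect complexes. Hence the $U_i$ are indecomposable and their classes form a basis. If $\Lambda$ were in the thick subcategory generated by $U$, then $B$ would be in the thick subcategory generated by $T$, which is false.
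\end{proof}

\subsection{Products with projective lines}\label{products}

In geometry, we will add a whole copy of $D^b(X)$ at each step instead of a single object. The following condition prevents the additional objects from creating higher extensions.

\begin{df}
A full strong exceptional collection of line bundles $(G_1,\dots,G_r)$ is \emph{capped} if $G_r\otimes G_i^{-1}$ is globally generated for every $i$.
\end{df}

The collections \eqref{standard} are capped, as is $(\cO,\cO(1))$ on $\bb{P}^1$. External products of capped collections, in lexicographic order, are capped.

\begin{prop}\label{geo}
Let $X$ be a smooth projective variety with a capped collection, and let $\cE$ be an exceptional collection of coherent sheaves on $X$. For some $b\ge0$, there is a strong exceptional collection of vector bundles on $X\times(\bb{P}^1)^b$ with the same defect as $\cE$.
\end{prop}
\begin{proof}
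We describe a step that replaces $X$ by $X\times\bb{P}^1$. The latter again has a capped collection, so the step can be repeated.

Write $\cE=(E_1,\dots,E_m)$, and let $(G_1,\dots,G_r)$ be capped. Define vector bundles $N_i$ by the locally split sequences
\begin{equation}\label{cap}
0\to N_i\to H^0(G_r\otimes G_i^{-1})\otimes\cO\to G_r\otimes G_i^{-1}\to0.
\end{equation}
Choose a line bundle $H$ so ample that, for all $i$ and $l$, the sheaves $E_l\otimes H\otimes G_i^{-1}$ and $N_i\otimes E_l\otimes H\otimes G_r^{-1}$ are globally generated and have no higher cohomology. On $X\times\bb{P}^1$, set
\[ Q_i=(G_i\otimes H^{-1})\boxtimes\cO(-1),\qquad\tilde E_l=E_l\boxtimes\cO. \]
The $Q_i$ form a strong collection generating $D^b(X)\boxtimes\cO(-1)$. Hence $(Q_1,\dots,Q_r,\tilde E_1,\dots,\tilde E_m)$ is exceptional with the same defect as $\cE$. By the choice of $H$,
\[ \RHom(Q_i,\tilde E_l)=H^0(E_l\otimes H\otimes G_i^{-1})\otimes H^0(\cO(1)), \]
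and $\tilde E_l\otimes Q_r^{-1}$ is globally generated. We may therefore apply Lemma \ref{cut} with $\Pi=Q_r$. For any $j$, we obtain an exceptional collection of sheaves
\begin{equation}\label{newcol}
(Q_1,\dots,Q_{r-1},\Omega\tilde E_1,\dots,\Omega\tilde E_j,Q_r,\tilde E_{j+1},\dots,\tilde E_m)
\end{equation}
with the same defect as $\cE$.

We claim that $\epsilon$ vanishes on each pair in \eqref{newcol} containing some $Q_i$. Only the pairs $(Q_i,\Omega\tilde E_l)$ with $i<r$ remain to be checked. By \eqref{syz}, the complex $\RHom(Q_i,\Omega\tilde E_l)$ is the tensor product of $H^0(\cO(1))$ with the multiplication map
\[ H^0(G_r\otimes G_i^{-1})\otimes H^0(E_l\otimes H\otimes G_r^{-1})\to H^0(E_l\otimes H\otimes G_i^{-1}), \]
placed in degrees $0$ and $1$. By \eqref{cap}, the cokernel of this map embeds in $H^1(N_i\otimes E_l\otimes H\otimes G_r^{-1})=0$. This proves the claim.

Now perform the step $\dim X$ times, always cutting at the last position. Each time, every old member is replaced by the kernel of a surjection from a vector bundle onto its pullback. This lowers its local projective dimension wherever that is positive. The new members are line bundles, so we arrive at a collection of vector bundles. Further steps preserve this property.

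If the collection is not yet strong, cut between two members on which $\epsilon$ is positive. By Lemma \ref{cut} and the claim, the sum of $\epsilon$ over all pairs strictly decreases. After finitely many steps it is zero.
\end{proof}

Krah's collection already consists of vector bundles, so Remark \ref{six} gives an example of explicit size.

\begin{cor}
The rational eightfold $S\times(\bb{P}^1)^6$ has a strong exceptional collection of $832=\operatorname{rk}K_0$ vector bundles that is not full.
\end{cor}

\section{From modules to sheaves on a toric variety}\label{expand}

In order to use Proposition \ref{geo} on a toric variety, we need an exceptional collection of sheaves there with defect $\mathcal{P}$. In this section, we show that any exceptional collection of modules over a directed algebra can be transported to such a collection on some $\bb{F}_1^{\,n}$.

\subsection{Expansions}

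\begin{df}
An exact functor $\Phi\colon\mathcal{A}\to\mathcal{B}$ of abelian categories is an \emph{expansion} if it induces a fully faithful functor on bounded derived categories and there is a semiorthogonal decomposition
\[ D^b(\mathcal{B})=\langle\mathcal{L},\Phi D^b(\mathcal{A}),\mathcal{R}\rangle \]
in which $\mathcal{L}$ and $\mathcal{R}$ are exceptional collections of objects of $\mathcal{B}$.
\end{df}

A composition of expansions is an expansion. If $\cE$ is an exceptional collection in $\mathcal{A}$, then $(\mathcal{L},\Phi\cE,\mathcal{R})$ is an exceptional collection in $\mathcal{B}$ with the same defect.

\begin{lem}\label{extend}
Let $\Phi\colon\md A\to\md A'$ be an expansion and $M$ an $A$-module. Then $(N,V,\phi)\mapsto(\Phi N,V,\Phi\phi)$ is an expansion $\md A[M]\to\md A'[\Phi M]$.
\end{lem}
\begin{proof}
The functor is exact and takes the new projective $\Pi$ to the new projective $\Pi'$. By \eqref{ope}, it is fully faithful on $A$-modules and $\Pi$, which generate the derived category. We have
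\[ D^b(A'[\Phi M])=\langle\mathcal{L},\Phi D^b(A),\mathcal{R},\Pi'\rangle. \]
For $R$ in $\mathcal{R}$, we have $\RHom(R,\Pi')=\RHom(R,\Phi M)=0$. Thus $\mathcal{R}$ and $\Pi'$ may be interchanged.
\end{proof}

For a finite poset $P$, let $\md P$ be the category of functors from $P$ to finite dimensional vector spaces. It is the module category of a directed algebra, which we also denote by $P$. The indecomposable projective $Y_x$ has value $k$ at the elements $y\ge x$ and vanishes elsewhere. It satisfies $\RHom(Y_x,N)=N(x)$, and $Y_y\subset Y_x$ when $x\le y$.

\begin{rem}\label{convex}
Suppose that $P$ is the disjoint union of a lower set $P_-$ and an upper set $P_+$. Extension by zero from $P_+$ preserves projectives, and extension by zero from $P_-$ preserves injectives. Both are therefore fully faithful on derived categories, and $D^b(P)=\langle D^b(P_-),D^b(P_+)\rangle$. The simple modules of any finite poset can be ordered into a full exceptional collection, so both functors are expansions.
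\end{rem}

\subsection{Filtered complexes with spanning trees}

All homology in this subsection has rational coefficients. The next lemma is where we need the ground field to be $\bb{Q}$.

\begin{lem}\label{complex}
Let $M$ be a module over a finite poset $P$, and let $s=|P|+2$. There exist a finite simplicial complex $K$, subcomplexes $K_p$ for $p\in P$ with $K_p\subset K_q$ when $p\le q$, and a set $\mathcal{T}$ of $s$-simplices of $K$ such that the following hold.
\begin{enumerate}
\item The reduced homology of each $K_p$ is concentrated in degree $s$, and $p\mapsto\tilde H_s(K_p)$ is isomorphic to $M$.
\item If $L_0$ is the union of $\mathcal{T}$ and the $(s-1)$-skeleton of $K$, then $L_0$ and all $L_0\cap K_p$ have the homology of a point.
\end{enumerate}
\end{lem}
\begin{proof}
We start with a single vertex, lying in every $K_p$, and attach cells. To \emph{attach a $d$-cell at $p$}, we choose a map $S^{d-1}\to K_p$, make it simplicial, and form its simplicial mapping cone \cite[Section 2.C]{Hat}. The new simplices are added to $K$ and to each $K_q$ with $q\ge p$. They span a relative chain complex $C(e)$, where $e$ denotes the cell, whose homology is $\bb{Q}$ in degree $d$. All of our cells will have $d\ge s$, so each $K_p$ is always $(s-1)$-connected.

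Choose a projective cover $\bigoplus_iY_{p_i}\to M$, and attach an $s$-cell at each $p_i$ along the constant map. Then $\tilde H_s(K_\bullet)=\bigoplus_iY_{p_i}$. Let $N_0$ be the kernel of the cover.

Suppose inductively that the homology vanishes above degree $s+j$ and that we have a nonzero submodule $N_j\subset\tilde H_{s+j}(K_\bullet)$ isomorphic to the $(j+1)$-st syzygy of $M$. The global dimension of $P$ is less than $|P|$, so $s+j\le2s-2$. A projective cover of $N_j$ is given by finitely many classes $z_i\in\tilde H_{s+j}(K_{q_i})$. For an $(s-1)$-connected space, the rational Hurewicz map is an isomorphism in degrees at most $2s-2$ \cite{KK}. After multiplying the $z_i$ by nonzero integers, we can therefore represent them by maps from spheres. Attach an $(s+j+1)$-cell at $q_i$ along each of these maps.

By the long exact sequence of a pair, this divides $\tilde H_{s+j}(K_\bullet)$ by $N_j$ and makes $\tilde H_{s+j+1}(K_\bullet)$ equal to the kernel of the cover, which we call $N_{j+1}$. Other degrees are unchanged. The process stops when the syzygy vanishes, and then (1) holds.

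For each cell $e$, the complex $C(e)$ is exact in degrees less than $s$. We can thus choose a set $\mathcal{T}_e$ of its $s$-simplices whose boundaries form a basis of its $(s-1)$-cycles. The simplices of $C(e)$ of dimension less than $s$, together with $\mathcal{T}_e$, span an acyclic subcomplex $C'(e)$. Let $\mathcal{T}=\bigcup_e\mathcal{T}_e$. Filter the chains of $L_0$, relative to the initial vertex, by the order of attachment. The graded pieces are the $C'(e)$. For $L_0\cap K_p$, they are the $C'(e)$ with $e$ attached at an element at most $p$. This proves (2).
\end{proof}

\subsection{One-point extensions of posets}

\begin{prop}\label{poset}
For each finite poset $P$ and $P$-module $M$, there is a finite poset $P'$ and an expansion $\md P[M]\to\md P'$.
\end{prop}
\begin{proof}
Take $s$, $K$, $K_p$, and $\mathcal{T}$ from Lemma \ref{complex}. Choose a finite set $\Delta$ that contains the vertices of $K$ and has at least $s+2$ elements. Let $Q$ be the poset of nonempty subsets of $\Delta$, which we regard as the faces of a simplex. Let $L\subset Q$ be the subcomplex consisting of $\mathcal{T}$ and all faces of dimension less than $s$. Then $\Delta\notin L$ and $L\cap K_p=L_0\cap K_p$.

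Set $P'=Q\sqcup P$. Keep the orders on $Q$ and $P$, and declare $\sigma\le p$ when $\sigma\in K_p$. This is a partial order in which $P$ is an upper set, and we regard $P$-modules as $P'$-modules by extension by zero. For $\tau\in Q$, let $K_\tau$ be the full simplex on $\tau$. Thus $K_x=\{\sigma\in Q:\sigma\le x\}$ for every $x\in P'$.

We first construct the image of the new projective. Consider the complex of projective $P'$-modules
\[ C_d=\bigoplus_{\sigma\in Q\setminus L,\ \dim\sigma=d}Y_\sigma, \]
whose differential is the signed sum of the inclusions $Y_\sigma\subset Y_{\sigma'}$ over the facets $\sigma'\notin L$ of $\sigma$. Its value at $x\in P'$ is the relative chain complex $C_*(K_x,L\cap K_x)$. At $p\in P$, the homology is $M(p)$ in degree $s$ by Lemma \ref{complex}.

At $\tau\in Q$, the complex $L\cap K_\tau$ contains the $(s-1)$-skeleton of $K_\tau$ and has dimension at most $s$. It has no nonzero $s$-cycles because $L_0$ has none. Its reduced homology therefore lies in degree $s-1$, and the relative homology lies in degree $s$. Hence $C_*$ is a shift of a projective resolution of the module $Z=H_s(C_*)$. We have $Z|_P=M$, so $M\subset Z$, and $Z(\sigma)=0$ for $\sigma\in L$.

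Next, let $\sigma\in Q\setminus L$. Every $\tau\supset\sigma$ also lies outside $L$. So the complex $\Hom(C_*,Y_\sigma)$ has one basis element for each $\tau$ with $\sigma\subset\tau\subset\Delta$. Up to a shift, it is the augmented cochain complex of the simplex on $\Delta\setminus\sigma$. It is acyclic if $\sigma\ne\Delta$ and one dimensional if $\sigma=\Delta$. Since $Y_\Delta$ occurs exactly once in $C_*$, it follows that $\RHom(Z,Z)$ is one dimensional. That is, $Z$ is exceptional.

Let $\mathcal{L}_0$ consist of the $Y_\sigma$ with $\sigma\notin L$ and $\sigma\neq\Delta$, and let $\mathcal{R}$ consist of the $Y_\sigma$ with $\sigma\in L$. Order both by decreasing dimension. Recall that $\RHom(Y_\sigma,Y_\tau)=0$ unless $\tau\subset\sigma$. Together with the computations above, this shows that $(\mathcal{L}_0,Z,\mathcal{R})$ is exceptional. The subcategory it generates contains $Y_\Delta$ by the resolution $C_*$, and so is generated by all $Y_\sigma$ with $\sigma\in Q$. As $P$-modules vanish on $Q$, we obtain
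\[ D^b(P')=\langle D^b(P),\mathcal{L}_0,Z,\mathcal{R}\rangle=\langle\mathcal{L},D^b(P),Z,\mathcal{R}\rangle, \]
where $\mathcal{L}$ is the left mutation of $\mathcal{L}_0$ through $D^b(P)$. By Remark \ref{convex}, $\mathcal{L}$ consists of the modules $Y_\sigma/(Y_\sigma|_P)$.

Finally, define $\Phi(N,V,\phi)$ to be the pushout of $\phi\colon V\otimes M\to N$ along the inclusion $V\otimes M\to V\otimes Z$. The natural exact sequence
\[ 0\to N\to\Phi(N,V,\phi)\to V\otimes(Z/M)\to0 \]
shows that $\Phi$ is exact. It is extension by zero on $P$-modules, and it takes the inclusion $M\to\Pi$ to the inclusion $M\to Z$. For a $P$-module $N$, we have $\RHom(Z,N)=0$. The map $\RHom(N,M)\to\RHom(N,Z)$ is an isomorphism because $Z/M$ vanishes on $P$. Comparing with \eqref{ope}, we see that $\Phi$ induces an equivalence from $D^b(P[M])$ onto $\langle D^b(P),Z\rangle$. Thus $\Phi$ is an expansion.
\end{proof}

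\subsection{From posets to powers of $\bb{F}_1$}

Let $\sd P$ be the poset of nonempty chains in $P$, ordered by inclusion. Let $m\colon\sd P\to P$ send a chain to its largest element.

\begin{lem}\label{sd}
The pullback $m^*\colon\md P\to\md(\sd P)$ is an expansion.
\end{lem}
\begin{proof}
Fix $p\in P$. Consider the complex of the modules $Y_\tau$, where $\tau$ runs over the chains in $P_{\ge p}$, with the simplicial differential. Its value at $\sigma$ is the chain complex of the simplex on $\sigma\cap P_{\ge p}$, which is nonempty exactly when $m(\sigma)\ge p$. So it is a projective resolution of $m^*Y_p$. Consequently, $\RHom(m^*Y_p,m^*N)$ is computed by the complex with terms
\[ \prod_{p\le p_0<\dots<p_d}N(p_d). \]
This is the standard complex for the derived limit of $N$ over $P_{\ge p}$. As $p$ is the least element, the derived limit is $N(p)=\RHom(Y_p,N)$. Hence $m^*$ is fully faithful on derived categories.

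For $\sigma$ with at least two elements, set $R_\sigma=Y_{\{m(\sigma)\}}/Y_\sigma$. Then $\RHom(R_\sigma,N)$ is the two-term complex $N(\{m(\sigma)\})\to N(\sigma)$. This is acyclic when $N$ is in the image of $m^*$. For $N=R_\tau$, both terms vanish unless $m(\tau)\in\sigma$, which forces $m(\tau)\le m(\sigma)$. If $m(\tau)=m(\sigma)$, the complex is $k$ in degree zero when $\tau\subset\sigma$, and is acyclic otherwise. Thus the $R_\sigma$ form an exceptional collection $\mathcal{R}$ when ordered first by decreasing $m(\sigma)$, in a linear extension of $P$, and then by decreasing size.

It remains to see that $\langle m^*D^b(P),\mathcal{R}\rangle$ contains every $Y_\sigma$. We use descending induction on $p=m(\sigma)$. By the inductive hypothesis, this subcategory contains all modules supported on the upper set $m^{-1}(P_{>p})$. The module $Y_{\{p\}}$ surjects onto the pullback of the simple module at $p$, with kernel supported on that set. Hence the subcategory contains $Y_{\{p\}}$, and therefore also $Y_\sigma=\ker(Y_{\{p\}}\to R_\sigma)$ for the other chains with $m(\sigma)=p$.
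\end{proof}

\begin{lem}\label{cube}
Let $2^{[n]}$ be the poset of all subsets of $\{1,\dots,n\}$. There is an expansion $\md2^{[n]}\to\Coh(\bb{F}_1^{\,n})$.
\end{lem}
\begin{proof}
Let $e\subset\bb{F}_1$ be the exceptional curve. Twisting \eqref{standard} gives the full strong collection
\[ \big(\cO(-e),\cO,\cO(h-e),\cO(2h-e)\big), \]
and $\Hom(\cO(-e),\cO)=k$. The external products of these bundles form a full strong collection on $\bb{F}_1^{\,n}$ for any linear extension of the product order. Choose one that begins with the products of the first two bundles. These are the ideal sheaves $\cO(-\sum_{i\in\sigma}e^{(i)})$ for $\sigma\in2^{[n]}$, where $e^{(i)}$ is the pullback of $e$ from the $i$-th factor.

The morphisms between these ideal sheaves are the multiples of the inclusions, so their endomorphism algebra is the algebra of $2^{[n]}$. By \cite{Bo}, the derived tensor product with their sum is a fully faithful functor taking $Y_\sigma$ to $\cO(-\sum_{i\in\sigma}e^{(i)})$. It takes the simple module at $\sigma$ to the external product of $\cO(-e)$ on the factors in $\sigma$ and $\cO_e$ on the other factors. This is a sheaf, so the functor is exact. The remaining line bundles serve as $\mathcal{R}$.
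\end{proof}

\begin{cor}\label{toricexp}
For each directed $\bb{Q}$-algebra $A$, there is an integer $n$ and an expansion $\md A\to\Coh(\bb{F}_1^{\,n})$.
\end{cor}
\begin{proof}
We first find an expansion to the modules over a poset, by induction on the number of simple modules. The algebra $k$ is that of a one-element poset. If $A=A_1[M]$ and $\Phi\colon\md A_1\to\md P_1$ is an expansion, then Lemma \ref{extend} and Proposition \ref{poset} give expansions
\[ \md A\to\md P_1[\Phi M]\to\md P \]
for some finite poset $P$.

Let $n=|P|$. The poset $\sd P$ is an upper set in $\sd P\cup\{\emptyset\}$, which is a lower set in $2^{[n]}$. We conclude by Lemma \ref{sd}, Remark \ref{convex}, and Lemma \ref{cube}.
\end{proof}

\section{Strong collections on toric Fano varieties}\label{final}

We now combine the two constructions.

\begin{proof}[Proof of Theorem \ref{main}]
Take the algebra $B_0$ and the collection $\cE_0$ from Section \ref{modules}. By Corollary \ref{toricexp}, there is an expansion $\Phi\colon\md B_0\to\Coh(\bb{F}_1^{\,a})$ for some $a$. Then $(\mathcal{L},\Phi\cE_0,\mathcal{R})$ is an exceptional collection of sheaves on $\bb{F}_1^{\,a}$ with defect $\mathcal{P}$.

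This variety has a capped collection. Proposition \ref{geo} therefore gives a strong exceptional collection of vector bundles on some $X=\bb{F}_1^{\,a}\times(\bb{P}^1)^b$ with defect $\mathcal{P}$. Since $K_0(\mathcal{P})=0$, its length is $\operatorname{rk}K_0(X)=4^a2^b$. Since $\mathcal{P}\ne0$, it is not full.
\end{proof}

The variety $X$ also has a full strong exceptional collection of line bundles. Let $G$ be their sum. After a sufficiently ample twist, $\RHom(G,-)$ takes the bundles of Theorem \ref{main} to modules, which gives the following.

\begin{cor}
The rank question has a negative answer for the endomorphism algebra of a full strong exceptional collection of line bundles on a smooth toric Fano variety.
\end{cor}

\begin{rem}
The mirror to $X$ is
\[ W=\sum_{i=1}^a\Big(x_i+y_i+c_ix_iy_i+\frac{c_i'}{x_iy_i}\Big)+\sum_{j=1}^b\Big(z_j+\frac{c_j''}{z_j}\Big). \]
Under homological mirror symmetry, our bundles become a collection with as many objects as $W$ has critical points. Its morphisms go in one direction and lie in degree zero, and its classes form a basis of the Grothendieck group. It is nevertheless not a distinguished basis of thimbles, since such a basis generates. Mutations and autoequivalences preserve the defect, so the same holds after any sequence of mutations and of the monodromy functors of \cite{Han}. We do not know whether its members are individually isomorphic to thimbles.
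\end{rem}

\begin{thebibliography}{NRS}
\small
\bibitem[Ab]{Ab} M. Abouzaid, \emph{Morse homology, tropical geometry, and homological mirror symmetry for toric varieties}, Selecta Math. 15 (2009).
\bibitem[AI]{AI} T. Aihara and O. Iyama, \emph{Silting mutation in triangulated categories}, J. London Math. Soc. 85 (2012).
\bibitem[AW]{AW} K. Altmann and F. Witt, \emph{The structure of exceptional sequences on toric varieties of Picard rank two}, Algebr. Comb. 7 (2024).
\bibitem[Bo]{Bo} A. Bondal, \emph{Representations of associative algebras and coherent sheaves}, Math. USSR-Izv. 34 (1990).
\bibitem[Bon]{Bon} K. Bongartz, \emph{Tilted algebras}, in Representations of Algebras, Lecture Notes in Math. 903, Springer, 1981.
\bibitem[BW]{BW} L. Borisov and C. Wang, \emph{On strong exceptional collections of line bundles of maximal length on Fano toric Deligne-Mumford stacks}, Asian J. Math. 25 (2021).
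\bibitem[CZ]{CZ} G. Carlsson and A. Zomorodian, \emph{The theory of multidimensional persistence}, Discrete Comput. Geom. 42 (2009).
\bibitem[GS]{GS} B. Gammage and V. Shende, \emph{Mirror symmetry for very affine hypersurfaces}, Acta Math. 229 (2022).
\bibitem[GPS]{GPS} S. Ganatra, J. Pardon, and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).
\bibitem[Han]{Han} A. Hanlon, \emph{Monodromy of monomially admissible Fukaya-Seidel categories mirror to toric varieties}, Adv. Math. 350 (2019).
\bibitem[Hap]{Hap} D. Happel, \emph{Selforthogonal modules}, in Abelian Groups and Modules (Padova, 1994), Kluwer, 1995.
\bibitem[Hat]{Hat} A. Hatcher, \emph{Algebraic Topology}, Cambridge University Press, 2002.
\bibitem[HP]{HP} L. Hille and M. Perling, \emph{Tilting bundles on rational surfaces and quasi-hereditary algebras}, Ann. Inst. Fourier 64 (2014).
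\bibitem[JS]{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.
\bibitem[Ka]{Ka} M. Kalck, \emph{A finite dimensional algebra with a phantom (a corollary of an example by J. Krah)}, preprint, 2023.
\bibitem[KK]{KK} S. Klaus and M. Kreck, \emph{A quick proof of the rational Hurewicz theorem and the computation of the rational homotopy groups of spheres}, Math. Proc. Cambridge Philos. Soc. 136 (2004).
\bibitem[Kr]{Kr} J. Krah, \emph{A phantom on a rational surface}, Invent. Math. 235 (2024); arXiv:2304.01269.
\bibitem[Kuw]{Kuw} T. Kuwagaki, \emph{The nonequivariant coherent-constructible correspondence for toric stacks}, Duke Math. J. 169 (2020).
\bibitem[Kuz]{Kuz} A. Kuznetsov, \emph{Semiorthogonal decompositions in algebraic geometry}, Proceedings of the ICM, Seoul, 2014.
\bibitem[NRS]{NRS} A. Neeman, A. Ranicki, and A. Schofield, \emph{Representations of algebras as universal localizations}, Math. Proc. Cambridge Philos. Soc. 136 (2004).
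\bibitem[No]{No} A. Nordskova, \emph{Disconnected $\mathrm{Stab}(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.
\bibitem[Or]{Or} D. Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. 302 (2016).
\bibitem[Pi]{Pi} D. Pirozhkov, \emph{Admissible subcategories of del Pezzo surfaces}, Adv. Math. 424 (2023); arXiv:2006.07643.
\bibitem[Ri]{Ri} J. Rickard, \emph{Derived categories and stable equivalence}, J. Pure Appl. Algebra 61 (1989).
\bibitem[RS]{RS} J. Rickard and A. Schofield, \emph{Cocovers and tilting modules}, Math. Proc. Cambridge Philos. Soc. 106 (1989).
\bibitem[Ya]{Ya} L. Yang, \emph{Exceptional sequences of line bundles on $\mathrm{Fl}(1,\ell;\ell+1)$}, arXiv:2611.17782.
\end{thebibliography}

\end{document}
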